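\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fm}{\mathfrak m}
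\newcommand{\fr}{\mathfrak r}
\newcommand{\sd}{\mathsf d}
\newcommand{\ve}{\varepsilon}
\newcommand{\mcf}{\textsc{mcf}}
\newcommand{\rot}{\mathrm{rot}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Finiteness of MCF neckpinches]
{Finiteness of mean curvature flow neckpinches in generic Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider hypersurfaces of any dimension moving by mean curvature in a manifold with a generic
Riemannian metric. With no restriction on the initial data, we show that every cylindrical singularity
of every solution is isolated in space-time, that the curvature blows up at most polynomially near it,
and that its singularity models are all self-similar. In particular, every mean convex flow in such a
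closed manifold has finitely many singular points in bounded time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We show here that one generic choice of the ambient metric controls the neckpinches of \emph{all}
solutions of mean curvature flow (\mcf) at once. In any dimension, and whatever the initial data, each
cylindrical singularity is then \textsc{(i)} isolated in space-time, with a polynomial curvature bound,
and \textsc{(ii)} modeled at every scale on a self-similar solution. Consequently \textsc{(iii)} mean convex
solutions have finitely many singular points in bounded time. The exact statements come at the end of this
section, after a review of what is known.

By a \emph{flow} in a Riemannian manifold $(Y^{n+1},g)$ we mean an $n$-dimensional integral Brakke flow in
an open subset of $Y\times\bR$ that is unit-regular, i.e.~smooth near each point of Gaussian density one.
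By Huisken's monotonicity formula \cite{Hu}, its tangent flows shrink self-similarly. A singular point is
\emph{$k$-cylindrical}, $0\leq k\leq n-1$, if some tangent flow there is a round $\bR^k\times\bS^{n-k}$ of
multiplicity one. These are the stable singularity models of Colding and Minicozzi \cite{CM12}, and in an
important case no others occur \cite{Wh00,Wh03,HH}.

\begin{thmA}[White; Haslhofer--Hershkovits]
The level set flow of the boundary of a smooth, strictly mean convex domain in a closed Riemannian manifold
is a flow all of whose singular points are cylindrical.
\end{thmA}

We call these solutions \emph{mean convex flows}. A cylindrical tangent flow is singular along its whole axis,
so it does not reveal whether the singularity is isolated. Gang and Knopf \cite{GK} proved that a surface close to a
standard neck pinches at a single point, with a universal logarithmic profile. They proposed that this is
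how generic neckpinches behave. The corresponding normal forms in higher dimensions were found by Gang \cite{Ga}
and Sun--Xue \cite{SX}, and singularities with the full logarithmic profile are now called nondegenerate.
Following work of Sz\'ekelyhidi \cite{Sz1,Sz2}, the proposal was recently confirmed \cite{DHS}.

\begin{thmB}[Daniels-Holgate--Hershkovits--Sz\'ekelyhidi]
If the flow of a closed hypersurface in $\bR^{n+1}$ has only cylindrical singularities, then there are
arbitrarily $C^2$-small perturbations of the hypersurface whose flows have finitely many singular points, all
spherical or nondegenerate.
\end{thmB}

Theorem~B says nothing about the exceptional initial data, which one must confront when flowing a given
hypersurface or a family of them; the case of families is raised in \cite{DHS}. For such data a neck can be
degenerate to any order \cite{AV}, and a thin torus of revolution collapses onto a circle. The general structure
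theorems place the singular set in Lipschitz or $C^{2,\alpha}$ submanifolds, up to lower-dimensional parts
\cite{CM16,SWX}; see also \cite{BSW,Fin}. White \cite{Wh02} conjectured that in $\bR^3$ it consists of isolated
points and curves. One also asks whether there are finitely many singular times, and whether all blow-up limits are
self-similar. We refer to the surveys \cite{CMP,Ha} for this circle of problems. Bamler and Lai \cite{BL1,BL2} have
classified the candidate blow-up limits, and their list includes the ancient ovals, which are not self-similar.

In an arbitrary smooth metric no finiteness theorem can hold. Tsiamis \cite{Ts} shows that every closed subset of
$\bR^k$ is the first-time singular set of an ancient solution with positive mean curvature, for some metric arbitrarily
close to the Euclidean one. We prove that for a generic metric all of this behavior disappears, including the collapsing
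torus. As in White's bumpy metrics theorem \cite{Wh91}, the metric is chosen first, and the conclusion holds for every
solution. The difference is that the solutions here form an infinite-dimensional family, so one cannot hope to make every
singularity nondegenerate. We show instead that each is degenerate to finite order only. Our theorem does not decide
the questions above for the Euclidean metric itself, which is not generic.

\medskip

The paper is organized in the following way. Section~\ref{Prelim} contains notation, our assumptions, and an outline.
Section~\ref{Evolve} introduces a renormalization map for tubes. The bootstrap machine of Section~\ref{Boot}
shows that this map describes the flow with high accuracy. In Section~\ref{Potential} we attach to a cylindrical
singularity, in any metric, a function whose approximate critical points include all nearby singular points.
Section~\ref{Perturb} determines how that function depends on the metric, and Section~\ref{Finish} finishes the
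proof. Some technical lemmas are deferred to the appendices.

To state our result, let $d$ be the parabolic distance on space-time, with balls $P(X,r)$. The \emph{regularity scale}
$\fr(X)$ is the supremum of those $r\leq1$ for which the flow in $P(X,r)$ is a smooth, possibly empty, family of properly
embedded multiplicity-one hypersurfaces with curvature at most $1/r$. Thus $\fr$ vanishes exactly on the singular set.

\begin{main}
Let $Y^{n+1}$ be a smooth manifold, $n\geq2$. Let $\fG$ be either the space of all smooth metrics on $Y$ or a single
conformal class, with the $C^\infty_{\mathrm{loc}}$ topology. The following statements hold for every $g$ in a residual
subset of $\fG$.

\textsc{(i)} For every flow in $(Y,g)$ and every cylindrical singularity $X_0$ of that flow, there is $\kappa<\infty$
such that
\[
 \fr(X)\geq d(X,X_0)^\kappa\qquad\text{for all $X$ near $X_0$.}
\]
In particular, $X_0$ is an isolated point of the space-time singular set.

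\textsc{(ii)} Let $X_0$ be $k$-cylindrical, let $X_i\to X_0$, and let $\ell_i\to0$ be positive with $\fr(X_i)\leq\ell_i$.
Then the parabolic dilations by $\ell_i^{-1}$ about $X_i$ subconverge either to a shrinking round $\bR^k\times\bS^{n-k}$
or, if $k\geq1$, to the product of $\bR^{k-1}$ with a translating bowl soliton.

\textsc{(iii)} If $Y$ is closed, every mean convex flow in $(Y,g)$ has finitely many singular points in each bounded
time interval. It has finitely many altogether if it becomes extinct or if $n\leq6$.
\end{main}

For the arrival time $\mathsf u$ of a mean convex flow, Part~\textsc{(i)} gives a {\L}ojasiewicz inequality
$|\nabla\mathsf u(p)|\geq c\operatorname{dist}(p,p_0)^\kappa$ near each critical point $p_0$, although the metric is
merely smooth.

\section{Preliminaries}\label{Prelim}

\subsection{Notation}
Until Section~\ref{Finish} we fix $1\leq k\leq n-1$ and work in a coordinate chart. Put $m=n-k$, $r_0=\sqrt{2m}$, and
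$\sigma=n+4$. We split $\bR^{n+1}=\bR^k\times\bR^{m+1}$ and write $Q_R=B^k_R\times B_R^{m+1}$. The \emph{graph} of a
function $u(y,\omega)$ on a subset of $\bR^k\times\bS^m$ is the set of points $(y,(r_0+u)\omega)$. The graph of $0$ is the
\emph{standard cylinder}. Fix a smooth cutoff $\chi$ equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$, and let
$\chi_R(y)=\chi(|y|/R)$.

A \emph{frame} is a matrix $E\in\mathrm{GL}(n+1)$. It is \emph{orthonormal at} $X=(p,t)$ if $E^{\mathsf T}g(p)E=I$. The
\emph{magnified flow} $\cM(X,E,s)$ is the image of a flow $\cM$ under
\[
 (p',t')\mapsto\big(s^{-1}E^{-1}(p'-p),\,s^{-2}(t'-t)\big),
\]
and the \emph{slice} $\cS(X,E,s)$ is its time $-1$ slice. When we say that a slice is a graph in $Q_R$, we include that the
flow is smooth with multiplicity one there. In the ball of radius $\frac12s^{-1/2}$, the magnified flow moves by mean
curvature for the metric $I+\gamma$, where
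\[
 \gamma(w)=\gamma(X,E,s)(w):=\chi(s^{1/2}|w|)\big\{E^{\mathsf T}g(p+sEw)E-I\big\},\qquad w\in\bR^{n+1}.
\]
We write $\|\gamma\|$ for the $C^{\sigma+7}$ norm. Given $\lambda>0$, let $\cH$ be the Hilbert space of functions on
$\bR^k\times\bS^m$ with norm
\[
 \|v\|^2:=\sum_{l\leq\sigma}\int|\nabla^lv|^2e^{-2\lambda|y|^2}\,\mathrm dy\,\mathrm d\omega .
\]
Finally, $\cP_N$ is the space of real polynomials of degree at most $N$ on $\bR^k$.

\subsection{Main Assumptions}\label{Assume}
We consider a metric $g$, a flow $\cM$, and a point $X_0=(p_0,t_0)$ with the following properties, for a constant
$\Lambda\geq20$ and a \emph{modulus} $\ve(s)$ that tends to $0$ with $s$.
\begin{itemize}
\item[{[A1]}] On $B(p_0,1/\Lambda)$, the metric is smooth, $g\geq\Lambda^{-1}I$, and $\|g\|_{C^{\sigma+8}}\leq\Lambda$.
\item[{[A2]}] The flow is defined in $P(X_0,1/\Lambda)$, and has mass at most $\Lambda$ there at each time.
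\item[{[A3]}] For each $s\leq1/\Lambda$ there is a frame $E$, orthonormal at $X_0$, such that $\cS(X_0,E,s)$ is the graph in
$Q_{1/\ve(s)}$ of a function with $C^2$ norm at most $\ve(s)$.
\end{itemize}
An estimate is \emph{uniform} if it depends on $(g,\cM,X_0)$ only through $\Lambda$ and the modulus. By [A1], for $X$ near
$X_0$, bounded $E$, and small $s$, one has uniformly
\begin{equation}\label{gammasmall}
 \|\gamma(X,E,s)\|\leq C\big(s^{1/2}+|E^{\mathsf T}g(p)E-I|\big).
\end{equation}

We use the following standard facts \cite{Il,Wh05}. Under [A1]--[A2], flows magnified in orthonormal frames at points near $X_0$
and at scales $s\to0$ subconverge to ancient flows in Euclidean space. The convergence is in $C^{\sigma+2}_{\mathrm{loc}}$ away from the
singular set of the limit. In particular, $\fr(X)/s$ is bounded below if the origin is not singular for the limit. A Euclidean
flow that is smooth and equal to a round cylinder at one time is the shrinking cylinder afterwards.

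The tangent flows at a point form a connected set, and cylinders are isolated among shrinkers up to rotation \cite{CIM}. So all tangent
flows at a $k$-cylindrical point are $k$-cylinders; see also \cite{CM15,HZ}. Hence every such point satisfies [A1]--[A3] for some
$\Lambda$ and some modulus.

We also need one classification theorem, which combines the dichotomy and bowl uniqueness theorems of \cite{BL1}.

\begin{thmC}[Bamler--Lai]
Let $\cM$ be an ancient flow in $\bR^{n+1}$ such that $|t|^{-1/2}\cM_t$ converges locally smoothly, with multiplicity one, to the
standard cylinder as $t\to-\infty$. Then either the convergence is dominated by a nonzero quadratic mode of size
$1/\log|t|$, or $\cM$ is a shrinking round $\bR^k\times\bS^m$, or $\cM$ is the product of $\bR^{k-1}$ with a bowl soliton.
\end{thmC}

\begin{definition}
A \emph{flat sequence} is a sequence $X_i\to X_0$ with $d_i:=d(X_i,X_0)>0$ and $\fr(X_i)\leq d_i^{\kappa_i}$ for some
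$\kappa_i\to\infty$.
\end{definition}

Part~\textsc{(i)} of the Main Theorem says exactly that there are no flat sequences.

\subsection{Strategy of the proof}
Heuristically, the squared radius of a thin tube is $2m(T(x)-t)$, and singularities occur at the critical points of $T$. The true
vanishing time is too rough for this to be useful, so we build a substitute. We extend the evolution of tubes over one step of scales to
a smooth map of $\cH$. A point can be singular only if the slices centered there lie very near the center-stable manifold of this map. From
the equations of that manifold we extract a function $T$ of class $C^N$, for any given $N$, whose gradient vanishes to order $N$ along every flat
sequence. A flat sequence therefore forces the Taylor polynomial of $T$ into an algebraic set $\Sigma_N$, whose codimension tends to infinity with $N$.

Next we multiply the metric by a factor that oscillates with wavelength $\rho$ and amplitude $\rho^M$. This change is small in $C^{M-1}$, and at scale
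$\rho$ it moves the high Taylor coefficients of $T$ freely by amounts of size $\rho^M$. A change of flow could undo this. But because of parabolic smoothing, only a
bounded number of parameters of the flow matter at that scale and to that accuracy. The number depends on $M$ but \emph{not on $N$}.
For large $N$, a counting argument then produces a metric for which no flow meets $\Sigma_N$.

The renormalization viewpoint is that of Bricmont--Kupiainen \cite{BK}; a stable manifold for global graphs over a cylinder appears in \cite{Zh}. Section~\ref{Boot}
adapts known ideas: the matrix Riccati equation \cite{FL,Ga,SX}, a cutoff radius tied to the size of the solution \cite{CM15,BL1}, and the recentering
argument of Herrero--Vel\'azquez \cite{HV}. For the Euclidean metric, estimates like Theorem~\ref{Tube}(a) appear in \cite{SX,Sz2}. We give proofs because we need
Riemannian versions that are uniform and also hold at nearby points.

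\section{How a tube evolves}\label{Evolve}

Let $N\geq1$ and $K_*\geq2$. Let $\lambda>0$ be small depending only on $n$ and $N$; in particular, $\lambda\leq10^{-4}$ and $\lambda^{1/n}<\frac12$. Constants
in this section may depend on all of these. For $\epsilon>0$, call a function $v$ on $\bR^k\times\bS^m$ \emph{admissible} if
\[
 -\epsilon\leq v\leq K_*\qquad\text{and}\qquad\|\nabla v\|_{C^{\sigma-1}}\leq\epsilon .
\]
Let $\Gamma^l$ be the open $\epsilon$-ball in the space of symmetric matrix fields on $\bR^{n+1}$ with the $C^{\sigma+l+4}$ norm. Put
$I_\lambda=[-\frac12,-\frac14\lambda^2]$. The next two lemmas are proved in Appendix~\ref{AppA}.

\begin{lemma}\label{Renorm}
The following hold if $\epsilon$ is small.

\textsc{(i)} For admissible $v$ and $\gamma\in\Gamma^3$, the graph of $v$ at time $-1$ evolves by \mcf\ for $I+\gamma$ as a tube
$\{(x,r_{v,\gamma}(x,\omega,t)\omega)\}$ until time $-\frac14\lambda^2$. For $t\in I_\lambda$, the function $r_{v,\gamma}$ is bounded in $C^{\sigma+2}$, and
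\begin{equation}\label{Lip}
 \|r_{v,\gamma}-r_{v',\gamma'}\|_{C^{\sigma+2}(B_1(x)\times\bS^m)}\leq Ce^{4\lambda|x|^2}\big(\|v-v'\|+\|\gamma-\gamma'\|\big).
\end{equation}

\textsc{(ii)} The map defined by
\[
 \cR(v,\gamma)(y,\omega):=\lambda^{-1}r_{v,\gamma}(\lambda y,\omega,-\lambda^2)-r_0
\]
extends to a map $\cH\times\Gamma^3\to\cH$ whose restriction to $\cH\times\Gamma^l$ is bounded in $C^l$ for $3\leq l\leq N+5$. The operator
$\cL:=D_v\cR(0,0)$ is compact.
\end{lemma}

Given $\epsilon_0\in(0,\epsilon)$, call a slice \emph{$R$-tubular} if in $Q_R$ it is the graph of a function $u$ with $-\epsilon_0\leq u\leq K_*$ and
$\|\nabla u\|_{C^{\sigma-1}}\leq\epsilon_0$. Its \emph{state} is $v=\chi_Ru$.

\begin{lemma}\label{Step}
Assume [A1]--[A2]. There are uniform $\epsilon_0$ and $R_0$ with the following property. Let $\cS(X,E,s)$ be $R$-tubular with state $v$, where
$R_0\leq R\leq s^{-1/4}$, and let $\gamma=\gamma(X,E,s)$ satisfy $\|\gamma\|\leq\epsilon_0$. Then $v$ is admissible, and:

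\textsc{(i)} For $t\in I_\lambda$, the flow $\cM(X,E,s)$ in $Q_{R/4}$ is a tube whose radius function satisfies
$\|r-r_{v,\gamma}\|_{C^{\sigma+2}}\leq Ce^{-R^2/200}$. In particular, $\cS(X,E,\lambda s)$ is the graph in $Q_{4R}$ of a function $u^+$, and
\begin{equation}\label{steperror}
 \|\chi_{R^+}u^+-\cR(v,\gamma)\|\leq e^{-\lambda R^2/20}\qquad\text{for }R/2\leq R^+\leq4R.
\end{equation}

\textsc{(ii)} Let $c$ be a constant such that $c$ and the constant $\cR(c,0)$ lie in $[-\frac12\epsilon_0,K_*-1]$. If
$\|v-c\|+\|\gamma\|\leq e^{-\lambda^2R^2}$, then $\|u^+-\cR(c,0)\|_{C^{\sigma+2}}\leq e^{-\lambda^2R^2/2}$ on $\{|y|<4R\}$. Hence the new slice is $4R$-tubular.
\end{lemma}

Linearizing \mcf\ gives $\cL=e^{\tau_*L}$, where $\tau_*=-2\log\lambda$ and
\[
 L=\Delta_y-\tfrac12y\cdot\nabla_y+\tfrac1{2m}\Delta_{\bS^m}+1 .
\]
The operator $L$ is self-adjoint in $L^2(e^{-|y|^2/4})$. That space contains $\cH$, and $\cH$ contains all the eigenfunctions. So the nonzero eigenvalues of $\cL$ on
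$\cH$, and their spectral projections, are the usual ones. The product of a Hermite polynomial of degree $i$ and a spherical harmonic of degree $l$ has eigenvalue
$\lambda^{i-2+l(l+m-1)/m}$. The eigenvalues are at most $\lambda^{1/n}$, except for these:
\[
 \begin{tabular}{ccc}
 \emph{Eigenvalue} & \emph{Eigenfunctions} & \emph{Projection}\\
 $\lambda^{-2}$ & $1$ & $\Pi_0$\\
 $\lambda^{-1}$ & $\omega_1,\dots,\omega_{m+1}$ & $\Pi_\omega$\\
 $\lambda^{-1}$ & $y_1,\dots,y_k$ & $\Pi_y$\\
 $1$ & $\omega\cdot By$ & $\Pi_\rot$\\
 $1$ & $\psi_A:=\frac{r_0}{4\tau_*}(y\cdot Ay-2\tr A)$ & $\Pi_c$
 \end{tabular}
\]
Here $B$ is any $(m+1)\times k$ matrix, and $A$ is a symmetric $k\times k$ matrix with operator norm $|A|$. Put $\Pi_u=\Pi_0+\Pi_\omega+\Pi_y$ and
$\Pi_s=1-\Pi_u-\Pi_c$. Choose equivalent norms $|\cdot|$ on the ranges of $\Pi_u$ and $\Pi_s$ so that $\cL$ at least doubles the first and $(1-\Pi_\rot)\cL$ at least halves the second.

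For functions independent of $\omega$, rescaled \mcf\ reads $\partial_\tau v=Lv-v^2/(2r_0)$ up to cubic terms. The degree-two Hermite component of
$(y\cdot Ay-2\tr A)^2$ is $8(y\cdot A^2y-2\tr A^2)$. Hence Duhamel's formula gives
\begin{equation}\label{quad}
 \Pi_c\cR(\psi_A,0)=\psi_{A-A^2}+O(|A|^3).
\end{equation}

We shall use one linear estimate repeatedly.

\begin{lemma}\label{Dich}
Suppose $\lambda^{-\theta}$ is not an eigenvalue of $\cL$, and let $\Pi^\theta$ be the spectral projection for the larger eigenvalues. If
$\sup_j\|\cL_j-\cL\|$ is small depending on $\theta$, then the recurrence $\xi_{j+1}=\cL_j\xi_j+f_j$, $a\leq j<b$, has a unique solution with prescribed
$(1-\Pi^\theta)\xi_a$ and $\Pi^\theta\xi_b$. It satisfies
\[
 \max_j\lambda^{\theta j}\|\xi_j\|\leq C\Big(\lambda^{\theta a}\|(1-\Pi^\theta)\xi_a\|+\lambda^{\theta b}\|\Pi^\theta\xi_b\|+\max_j\lambda^{\theta j}\|f_j\|\Big),
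\]
with $C$ independent of $a$ and $b$.
\end{lemma}

\begin{proof}
If $\cL_j=\cL$, solve for $(1-\Pi^\theta)\xi_j$ forward from $a$ and for $\Pi^\theta\xi_j$ backward from $b$, and sum geometric series. The general case follows by a Neumann series.
\end{proof}

Note that $\Pi^\theta=\Pi_u$ for $0<\theta<1$, and $\Pi^\theta=\Pi_0$ for $1<\theta<2$.

\section{The bootstrap machine}\label{Boot}

In this section we assume [A1]--[A3]. We use Section~\ref{Evolve} with $N=1$, with a value $\lambda=\lambda_1$ that depends only on $n$, and with $K_*$ to be chosen. Put $s_j=\lambda^j$.

\subsection{Inputs}
A \emph{link} of index $j$ at a point $X$ near $X_0$ consists of a frame $E_j$, orthonormal at $X$, and a number $\eta_j\in(0,1)$, subject to two conditions. The constant $C_1\geq1$ is fixed below.
\begin{itemize}
\item[{[C1]}] The slice $\cS(X,E_j,s_j)$ is $R_j$-tubular, where $\eta_j=e^{-3\lambda^2R_j^2}$.
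\item[{[C2]}] Let $v_j$ be its state. Put $\mu_j=|\Pi_uv_j|$, $\psi_{A_j}=\Pi_cv_j$, and $\delta_j=\mu_j+|A_j|+\eta_j$. Then
\[
 |\Pi_sv_j|\leq\eta_j,\qquad\delta_j^2\leq C_1\eta_j,\qquad s_j\leq\eta_j^8 .
\]
\end{itemize}
A link is \emph{balanced} if $\mu_j\leq2C_1\delta_j^2$.

\subsection{Outputs}

\begin{theorem}\label{Tube}
There is a frame $E$, orthonormal at $X_0$, and for each $K\geq1$ there is $K_1=K_1(n,K)$, with the following property. For $s$ a power of $\lambda_1$, the slice
$\cS(X,E,s)$ is the graph in $Q_{K|\log s|^{1/2}}$ of a function $u$ with
\[
 -o(1)\leq u\leq K_1,\qquad\|\nabla u\|_{C^{\sigma-1}}+\sup_{|y|\leq1}|u|=o(1),
\]
in each of these situations:
\begin{itemize}
\item[(a)] $X=X_0$ and $s\to0$, in which case the estimate is uniform;
\item[(b)] $X=X_i$ runs through a flat sequence, $d_i^K\leq s\leq d_i^{3/4}$, and $i\to\infty$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{Modulus}
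After $\Lambda$ is increased, [A3] holds with the modulus $\ve_*(s)=(\log|\log s|)^{-1/3}$.
\end{corollary}

\subsection{Structure}
The first step passes from one link to the next. A sequence of links obtained in this way is a \emph{chain}.

\begin{lemma}\label{Link}
There is a uniform $C_1$ such that, for every sufficiently small $\delta_*$, a link with $\delta_j\leq\delta_*$ is followed by a link of index $j+1$ with
\begin{gather*}
 \eta_{j+1}=\tfrac12\eta_j+C_1\delta_j^2,\qquad\mu_{j+1}\geq2\mu_j-C_1\delta_j^2,\qquad\delta_{j+1}\leq C_1\delta_j,\\
 |A_{j+1}-A_j+A_j^2|\leq C\delta_j(\mu_j+\eta_j),\qquad|E_{j+1}-E_j|\leq C\eta_j .
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{gammasmall} and [C2], we have $\|\gamma\|\leq\eta_j^3$ and $\|v_j\|+\|\gamma\|\leq C\delta_j\leq\eta_j^{1/3}$. So Lemma~\ref{Step}\textsc{(ii)} applies with $c=0$, and the error in
\eqref{steperror} is at most $\eta_j^3$. Define $\eta_{j+1}$ as stated. Since $\eta_{j+1}/\eta_j$ lies in $[\frac12,\frac12+C_1^2]$, we have $R_j/2\leq R_{j+1}\leq2R_j$.

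Write $\Pi_\rot\cR(v_j,0)=\omega\cdot By$, so that $|B|\leq C(\eta_j+\delta_j^2)$. Obtain $E_{j+1}$ from $E_j$ by the rotation with generator $(y,z)\mapsto(-B^{\mathsf T}z,By)$. On
$\{|y|<3R_j\}$ this replaces $u^+$ by $u^+-\omega\cdot By$, up to an error whose $C^\sigma$ norm over $B_1(y)$ is at most
\[
 C(1+|y|)^2|B|\big(|B|+\|u^+\|_{C^{\sigma+1}(B_2(y)\times\bS^m)}\big).
\]
By Lemma~\ref{Step}\textsc{(ii)}, the new slice satisfies [C1]. By \eqref{Lip} and Lemma~\ref{Step}\textsc{(i)}, the last norm is at most $C\delta_je^{8\lambda^3|y|^2}$. Therefore
\[
 v_{j+1}=(1-\Pi_\rot)\cR(v_j,0)+O\big(\delta_j(\eta_j+\delta_j^2)\big)=(1-\Pi_\rot)\cL v_j+O(\delta_j^2)
\]
in $\cH$. Once $\delta_*$ is small, the implied constants do not depend on $C_1$. For large $C_1$, the second expression gives [C2] and the bounds for $\mu_{j+1}$ and $\delta_{j+1}$. The first expression, Taylor's
theorem, and \eqref{quad} give the bound for $A_{j+1}$.
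\end{proof}

\begin{remark}\label{Tilt}
Consider a sequence of links with $\delta_j$ bounded below and at most $C_1\delta_*$, whose slices converge to a rotation of the standard cylinder. Then eventually
$\mu_j+|A_j|\leq C\delta_j^2$, with $C$ independent of $\delta_*$. Indeed, the limit is tilted by an angle $O(\delta_j)$, so its state has the form $\omega\cdot By+O(\delta_j^2)$.
\end{remark}

The second step shows that an unbalanced link forces regularity. It also fixes $\delta_*$.

\begin{lemma}\label{Escape}
Consider a sequence of unbalanced links, possibly in different flows, with $\delta_j\to0$. The chain that continues each link reaches a first index $j'$ with $\delta_{j'}>\delta_*$. One has $j'\leq Cj$ and
\begin{equation}\label{escaperate}
 \delta_l\leq\delta_j+C(2/3)^{j'-l}\qquad\text{for }j\leq l\leq j'.
\end{equation}
The flows $\cM(X,E_{j'},s_{j'})$ subconverge to a shrinking round $\bR^k\times\bS^m$ or to $\bR^{k-1}$ times a bowl, and $\liminf\fr(X)/s_{j'}>0$.
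\end{lemma}

\begin{proof}
Suppose link $l$ is unbalanced and $\delta_l\leq\delta_*$. Then $\mu_{l+1}\geq\frac32\mu_l$, while $|A_l|+\eta_l$ increases by at most $C\delta_l^2$. Hence
$\delta_{l+1}^2\leq\frac65\delta_l^2+10\mu_{l+1}^2$, and for small $\delta_*$,
\[
 2C_1\delta_{l+1}^2<\tfrac65\mu_l+20C_1\mu_{l+1}^2\leq\mu_{l+1}.
\]
So link $l+1$ is unbalanced as well, and $\mu_l$ grows geometrically until some index $j'$. Because $\mu_j\geq\eta_j^2\geq s_j^{1/4}$, we have $j'\leq Cj$. Summing the increments gives
$\delta_l\leq\delta_j+C\mu_l$. This proves \eqref{escaperate}, and shows that eventually $\mu_{j'}\geq c\delta_*$ with $c$ independent of $\delta_*$.

Since $\delta_{l+1}\leq C_1\delta_l$, we have $j'-j\to\infty$. Pass to a limit of the flows $\cM(X,E_{j'},s_{j'})$. By \eqref{escaperate} and Lemma~\ref{Link}, the limiting frames converge geometrically going back in time.
By \eqref{Lip} and Lemma~\ref{Step}\textsc{(i)}, the rescaled limit flow then converges to a cylinder as $t\to-\infty$, at a power rate in $|t|$ on compact sets. By Theorem~C, it is a cylinder or $\bR^{k-1}$ times a bowl.

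If the limit were singular at the origin, its time $-1$ slice would be a rotation of the standard cylinder. Remark~\ref{Tilt} would then give $\mu_{j'}\leq C\delta_*^2$, which is false for small $\delta_*$. So the origin is not singular, and the
bound for $\fr(X)$ follows.
\end{proof}

Since $\fr(X_0)=0$, there is a uniform $\delta_0\in(0,\delta_*)$ such that every link at $X_0$ with $\delta_j\leq\delta_0$ is balanced. The third step analyzes balanced chains.

\begin{lemma}\label{Riccati}
\textsc{(i)} There is an infinite chain at $X_0$ that satisfies, uniformly for large $j$,
\begin{equation}\label{ric}
 -Cj^{-6/5}\leq A_j\leq3/j,\qquad\mu_j+\eta_j\leq Cj^{-2}.
\end{equation}
Its frames converge to a frame $E$, with $|E_j-E|\leq C/j$.

\textsc{(ii)} Fix $K$. Let $X_i\to X_0$ with $d_i>0$, and define $j_1$ by $s_{j_1+1}<d_i^{1/2}\leq s_{j_1}$. For large $i$ there is a chain at $X_i$ that starts at index $j_1$ with $\delta_{j_1}\leq C/j_1$. For $j\leq Kj_1$ it satisfies
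\eqref{ric} and $|E_j-E|\leq C/j$ as long as it is balanced, with $C$ depending on $K$. If the sequence is flat, the chain is balanced for all $j\leq Kj_1$.
\end{lemma}

\begin{proof}
Let $a_j$ and $b_j$ be the norms of the positive and negative parts of $A_j$, and put $C_2=200C_1$. Suppose a link is balanced, with $|A_j|\leq3\beta$ and $\eta_j\leq C_2\beta^2$ for some small $\beta$. Then $\delta_j\leq7\beta$, and Lemma~\ref{Link} gives
\begin{equation}\label{ab}
 \eta_{j+1}\leq\tfrac34C_2\beta^2,\quad a_{j+1}\leq a_j-a_j^2+C\beta^3,\quad|b_{j+1}-b_j-b_j^2|\leq C\beta^3 .
\end{equation}

\textsc{(i)} Fix a small $b_*>0$, then a large $j_*$, and then a much larger $j_0$. Put $\beta_j=(j-j_0+j_*)^{-1}$. By [A3], there is a link of index $j_0$ with $\eta_{j_0}=\beta_{j_0}^2$ and
$\|v_{j_0}\|\leq\eta_{j_0}^2$. We claim that along its chain,
\[
 a_j\leq2\beta_j,\qquad\eta_j\leq C_2\beta_j^2,\qquad b_j\leq\beta_j^{6/5}.
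\]
A link with these bounds has $\delta_{j+1}\leq\delta_0$ if it is balanced, so balance is preserved. By \eqref{ab}, only the third bound can be the first to fail. Suppose it fails at $j$.

For $l\geq j$, apply \eqref{ab} with $\beta=b_l^{5/6}$. While $b_l\leq b_*$, we find inductively that $b_{l+1}\geq b_l+\frac12b_l^2$, and that the bounds $a_l\leq2b_l^{5/6}$ and $\eta_l\leq C_2b_l^{5/3}$ persist. So we reach a link with
$|A_l|\geq b_*$ and $\delta_l\leq Cb_*^{5/6}$. If this happened for arbitrarily large $j_0$, then [A3] and Remark~\ref{Tilt} would give $b_*\leq Cb_*^{5/3}$, which is false. This proves the claim with a uniform $j_0$, and \eqref{ric} follows. The
bound for the frames follows by summing $\eta_j$.

\textsc{(ii)} After magnification by $s_{j_1}^{-1}$, the point $X_i$ lies within $Cd_i^{1/2}$ of $X_0$. Take a frame orthonormal at $X_i$ within $Cd_i$ of $E_{j_1}$, and take $\eta=C_2j_1^{-2}$. By Lemma~\ref{Step} at index $j_1-1$, the resulting slice is tubular, and its
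state differs from $v_{j_1}$ by $O(d_i^{1/3}+\eta^3)$. By \eqref{ab}, $\eta_{j_1}\leq\frac45\eta$. So we have a link at $X_i$, with $a_{j_1}\leq3/j_1$ and $b_{j_1}\leq2j_1^{-6/5}$.

As long as its chain is balanced and $j\leq Kj_1$, estimate \eqref{ab} with $\beta=1/j$ gives inductively $a_j\leq3/j$, $\eta_j\leq C_2j^{-2}$, and
\[
 b_j\leq2j_1^{-6/5}+Kj_1\big(9j_1^{-12/5}+Cj_1^{-3}\big)\leq3j_1^{-6/5}.
\]
If an unbalanced link of index at most $Kj_1$ occurs for infinitely many $i$, apply Lemma~\ref{Escape} to the first one. It gives $\fr(X_i)\geq cs_{j'}\geq d_i^{CK}$, so the sequence is not flat.
\end{proof}

The last step carries this information out to distance $K|\log s|^{1/2}$.

\begin{proof}[Proof of Theorem~\ref{Tube}]
Let $s=s_j$, and let $q$ be the largest index with $s_q\geq2K|\log s|^{1/2}s$. Then $j-q=O(\log j)$. The numbers $\theta_l:=s_q/s_l$ satisfy $\theta_l\leq C(n,K)\sqrt j$ for $q\leq l\leq j$. In both situations, Lemma~\ref{Riccati}
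(with $3K$ in place of $K$) provides a link of index $q$ at $X=(p,t)$ that satisfies \eqref{ric}.

Define $R$ by $e^{-3\lambda^2R^2}=j^{-1/10}$, so that $R+1\leq R_q/2$. Fix $y_0\in\bR^k$ with $|y_0|\leq1$, and let $X'=(p+s_qE_q(y_0,0),t)$. The slice $\cS(X',E_q,s_q)$ is $R$-tubular. Translation by $y_0$ changes the weight of
$\cH$ on $\{|y|\leq R\}$ by a factor $j^{o(1)}$, and the cutoff costs $O(j^{-3})$. So by \eqref{ric}, the state of this slice is
\[
 w_q=c_q+\tfrac{r_0}{2\tau_*}y\cdot A_qy_0+\psi_{A_q}+O(j^{-3/2}),\qquad c_q:=\tfrac{r_0}{4\tau_*}y_0\cdot A_qy_0 .
\]
Define constants $c_l$ by
\[
 (r_0+c_l)^2=r_0^2+\theta_l^2\big\{(r_0+c_q)^2-r_0^2\big\}.
\]
By \eqref{ric}, we have $|c_l|\leq C\theta_l^2/j$ and $-Cj^{-1/5}\leq c_l\leq K_1-2$, where $K_1$ depends only on $n$ and $K$. We take $K_*=K_1$. The $c_l$ describe a shrinking round cylinder, so $c_{l+1}=\cR(c_l,0)$.

We show inductively that $\cS(X',E_q,s_l)$ is $R$-tubular for $q\leq l\leq j$, and that its state $w_l=c_l+h_l$ has $D_l:=j\|h_l\|/\theta_l\leq j^{1/8}$. If this holds at $l$, then $\|h_l\|\leq Cj^{-3/8}$, which is much less than
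$e^{-\lambda^2R^2}=j^{-1/30}$. Also $\|\gamma\|\leq Cs_q^{1/2}$. So by Lemma~\ref{Step} the next slice is tubular, and
\[
 h_{l+1}=\cL h_l+O\big((|c_l|+\|h_l\|)\|h_l\|+j^{-3}\big).
\]
We have $\|\cL^{l-l'}\|\leq C(\theta_l/\theta_{l'})^2$, and the form of $w_q$ gives $\|\cL^{l-q}h_q\|\leq C\theta_l/j$. Hence Duhamel's formula yields
\[
 D_l\leq C+Cj^{-1/2}\sum_{q\leq l'<l}\big(\theta_{l'}D_{l'}+D_{l'}^2\big).
\]
The squares contribute $O(j^{-1/4}\log j)$, and $\sum\theta_{l'}\leq C\sqrt j$. So Gronwall's inequality gives $D_l\leq C$, which closes the induction.

By Lemma~\ref{Step}\textsc{(ii)}, the slice $\cS(X',E_q,s)$ is therefore $o(1)$-close in $C^{\sigma+2}$ to the graph of $c_j$ in $Q_R$. Letting $y_0$ vary, we obtain the asserted description of $\cS(X,E_q,s)$ in
$B^k_{\theta_j}\times B^{m+1}_R$. Note that $c_j=0$ when $y_0=0$.

This slice contains no point $(\theta_jy_0,z)$ with $R\leq|z|\leq\theta_j$. Indeed, at some intermediate scale $s_l$, the distance of that point from the axis lies in $[\lambda R/2,R/2]$. The ball of radius $\lambda R/4$ about it then misses
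$\cS(X',E_q,s_l)$, and comparison with a shrinking sphere keeps the flow away from it up to the time of $X$.

Finally, $|E_q-E|\leq C/j$, so replacing $E_q$ by $E$ moves the points of $Q_{\theta_j}$ by $O(j^{-1/2})$ and preserves the description. The axis of $E$ is that of the tangent flow, so the same $E$ serves for all $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Modulus}]
The chain at $X_0$ has $\|v_j\|\leq C/j$ and $R_j\geq c\sqrt{\log j}$. By \eqref{Lip} and Lemma~\ref{Step}\textsc{(i)}, for $t\in I_\lambda$ the flow $\cM(X_0,E_j,s_j)$ is $j^{-1/2}$-close to the shrinking cylinder in
$Q_{(\log j)^{2/5}}$. These time intervals cover all small scales.
\end{proof}

\section{The potential of a singularity}\label{Potential}

\subsection{Inputs}
We assume [A1]--[A3] and take $E$ from Theorem~\ref{Tube}. Fix integers $N\geq2$ and $\nu\geq2N$. We now use Section~\ref{Evolve} with this $N$, and with $\lambda$ a sufficiently high power of $\lambda_1$. Choose $K\geq4\nu$ with
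\[
 \lambda K^2\geq20(N+5)(\nu+2N+8),
\]
and put $K_*=K_1(n,2K)+1$. Let $\rho=\lambda^J$, with $J$ even and large. We require one further condition:
\begin{itemize}
\item[{[Cg]}] $\rho^l|\partial^lg|\leq C_0\rho$ for $1\leq l\leq\sigma+2N+20$.
\end{itemize}
Any fixed smooth metric satisfies [Cg]. The constants below, and the lower bound for $J$, are uniform given $C_0$.

\subsection{Outputs}
Let $\fm\subset\bR[x_1,\dots,x_k]$ be the ideal of the origin, and let $(\nabla P)$ be the ideal generated by the partial derivatives of $P$. Define
\[
 \Sigma_N:=\big\{P\in\cP_N:\ \dim\bR[x]/\big((\nabla P)+\fm^N\big)\geq N\big\}.
\]
The next lemma is a form of Tougeron's theorem that finite determinacy holds in general \cite{To}. Its short proof is recalled in Appendix~\ref{AppC}.

\begin{lemma}\label{Algebra}
The set $\Sigma_N$ is a real algebraic cone, and $\codim\Sigma_N\to\infty$ as $N\to\infty$. If $T\in C^{N+1}$ satisfies $|\nabla T(x_i)|\leq C|x_i|^N$ along a sequence $0\neq x_i\to0$, then its Taylor polynomial
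$j^NT$ at $0$ lies in $\Sigma_N$.
\end{lemma}

Below we construct a function $T\in C^{N+3}$ on a fixed ball in $\bR^k$, the \emph{potential at scale $\rho$}, and prove the following.

\begin{theorem}\label{Flat}
If $X_0$ admits a flat sequence, then $j^NT\in\Sigma_N$.
\end{theorem}

\subsection{The flow as an approximate orbit}
From now on we use the coordinates $X=(x,z,t)$ of $\cM(X_0,E,\rho)$, in which $X_0$ is the origin. For $j\geq-J/2$, let $\gamma_j(X)$ and $v_j(X)$ be the metric perturbation and the state at $X$, for the frame $E$, the original scale
$\lambda^j\rho$, and the radius $R_j:=K|\log(\lambda^j\rho)|^{1/2}$. Put
\[
 e_j(X):=v_{j+1}(X)-\cR\big(v_j(X),\gamma_j(X)\big).
\]
By Theorem~\ref{Tube}(a), the slices at the origin are $R_j$-tubular with room to spare, and $\sup_j\|v_j(0)\|\to0$ as $J\to\infty$. By Lemma~\ref{Step}\textsc{(i)} at the preceding index, moving the center within $P(0,c_0\lambda^j)$ changes the
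graph function by $O(c_0)$ in $C^\sigma$. So for small $c_0$, these slices are still $R_j$-tubular and have $\|v_j(X)\|\leq\delta_1/2$, where $\delta_1$ is the constant of Lemma~\ref{Center} below. By \eqref{steperror},
\begin{equation}\label{e0}
 \|e_j\|\leq(\lambda^j\rho)^{\lambda K^2/20}\qquad\text{on }P(0,c_0\lambda^{j+1}).
\end{equation}

Now let $j\geq0$. By [Cg], the $X$-derivatives of $\gamma_j$ of orders $0,\dots,N+5$ are $O(\rho^{1/2})$ in $C^{\sigma+N+9}$. By [Cg] and interior Schauder estimates, $v_j$ is bounded in $C^{N+5}$ as an $\cH$-valued function of the scaled variables
$(\lambda^{-j}x,\lambda^{-j}z,\lambda^{-2j}t)$. By Lemma~\ref{Renorm}, so is $e_j$. Let $\varphi_j$ be parabolic rescalings of a fixed cutoff, equal to $1$ on $P(0,\frac12c_0\lambda^{j+1})$ and supported in $P(0,c_0\lambda^{j+1})$.
Interpolating with \eqref{e0} and using the choice of $K$, we obtain, in the variables $X$,
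\begin{equation}\label{eN}
 \|e_j\|_{C^{N+4}}+\|\varphi_je_j\|_{C^{N+4}}\leq C(\lambda^j\rho)^\nu .
\end{equation}

\begin{remark}\label{Nearby}
Let $X_i$ be a flat sequence, with $d_i$ measured in the new coordinates. For large $i$, these bounds for $v_j$ and $e_j$ also hold at $X_i$ whenever $1\geq\lambda^j\geq\lambda d_i^{4\nu}$. Indeed, either
$X_i\in P(0,\frac12c_0\lambda^{j+1})$, or Theorem~\ref{Tube}(b) applies at the indices $j-1,j,j+1$, and the argument above can be centered at $X_i$.
\end{remark}

\subsection{Construction of the potential}
For small $\delta_1>0$, put
\[
 \tilde\cR(v,\gamma):=\cL v+\chi\big(\|v\|^2/\delta_1^2\big)\big(\cR(v,\gamma)-\cL v\big).
\]
This agrees with $\cR$ when $\|v\|\leq\delta_1/2$. If $\|\gamma\|\leq\delta_1^2$, then $\|D_v\tilde\cR-\cL\|\leq C\delta_1$ on all of $\cH$. By \emph{data} we mean a triple
$\sd=(v,(\gamma_j)_{j\geq0},(f_j)_{j\geq0})$ with
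\[
 \|v\|<1,\qquad\sup_j\|\gamma_j\|_{C^{\sigma+N+9}}<\delta_1^2,\qquad\sup_j\|f_j\|<1 .
\]
With these norms the data form a convex open subset of a Banach space. The following lemma is proved in Appendix~\ref{AppB}.

\begin{lemma}\label{Center}
If $\delta_1$ is small, the following hold for all data.

\textsc{(i)} There is a unique sequence $\tilde v_j=O(\lambda^{-j/2})$ with
\[
 \tilde v_{j+1}=\tilde\cR(\tilde v_j,\gamma_j)+f_j,\qquad(1-\Pi_u)(\tilde v_0-v)=0 .
\]

\textsc{(ii)} Put $\tilde\cL_j=D_v\tilde\cR(\tilde v_j,\gamma_j)$. For each $\xi\in\cH$ there is a unique constant $\ell(\xi)$ such that the solution of $\xi'_{j+1}=\tilde\cL_j\xi_j'$ with $\xi_0'=\xi-\ell(\xi)$ is $O(\lambda^{-3j/2})$. In fact,
$\|\xi_j'\|\leq C\lambda^{-5j/4}\|\xi\|$.

\textsc{(iii)} As functions of $\sd$, the vectors $\tilde v_j$ and the linear functional $\ell$ have $C^{N+3}$ norms at most $C\lambda^{-j/4}$ and $C$, respectively.
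\end{lemma}

Define
\[
 G(\sd):=v-\tilde v_0\in\Pi_u\cH\qquad\text{and}\qquad F(\sd):=\ell\big(G(\sd)\big)\in\bR .
\]
Thus $\{G=0\}$ is the center-stable manifold, and $F$ is the fastest-growing part of the deviation from it. At $\sd=0$ we have $\tilde v_j=0$ and $\ell=\Pi_0$. Differentiating the recurrence there gives
\begin{equation}\label{dG}
 DG(0)\dot\sd=\Pi_u\dot v+\sum_{j\geq0}\cL^{-j-1}\Pi_u\big(D_\gamma\cR(0,0)\dot\gamma_j+\dot f_j\big),\qquad DF(0)=\Pi_0DG(0).
\end{equation}

We evaluate $F$ and $G$ on the data
\[
 \sd(X):=\big(v_0(X),(\gamma_j(X)),(\varphi_je_j(X))\big),\qquad X\in P(0,c_0),
\]
and regard them as functions of $X$. At the origin, $\tilde v_j=v_j(0)$ by uniqueness, so $F$ and $G$ vanish there.

As $J\to\infty$, the map $\sd(X)$ converges in $C^{N+3}$ to $(v^0(X),0,0)$, where $v^0$ describes the exact shrinking cylinder seen from $X$:
\[
 |(r_0+v^0)\omega+z|^2=2m(1-t).
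\]
At the points $(x,0,0)$ we have $v^0=0$, $\partial_tv^0=-r_0/2$, and $\nabla_zv^0=-\omega$. By \eqref{dG} and the implicit function theorem, the equations $F=0$ and $\Pi_\omega G=0$ therefore define a graph
\[
 t=T(x),\qquad z=Z(x)
\]
in a fixed neighborhood of the origin. This defines the potential $T$. The functions $T$ and $Z$ vanish at $0$, and they tend to zero in $C^{N+3}$ as $J\to\infty$. Near the origin, $|\partial_tF|\geq c$ and
\begin{equation}\label{ift}
 |t-T(x)|+|z-Z(x)|\leq C\big(|F(X)|+\|G(X)\|\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Flat}]
Let $X_i=(x_i,z_i,t_i)$ be a flat sequence. Write $d=d_i$, and define $b$ by $\lambda^{b+1}<d^{4\nu}\leq\lambda^b$. We evaluate all quantities at $X_i$, using Remark~\ref{Nearby}.

For $j<b$, the sequences $v_j$ and $\tilde v_j$ satisfy the same recurrence, apart from the term $(1-\varphi_j)e_j$. This term vanishes near $X_i$ unless $\lambda^j\leq Cd$. So by \eqref{eN}, it and its first derivatives are $O(d^\nu)$. Also
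$(1-\Pi_u)(v_0-\tilde v_0)=0$ and $\|v_b-\tilde v_b\|\leq C\lambda^{-b/4}$. Lemma~\ref{Dich} with $\theta=\frac12$ gives
\begin{equation}\label{shadow}
 \|v_j-\tilde v_j\|\leq C(\lambda^{b/4}+d^\nu)\lambda^{-j/2}\leq Cd^\nu\lambda^{-j/2}.
\end{equation}
Taking $j=0$ shows that $\|G\|+|F|\leq Cd^\nu$.

Now let $\partial$ be a derivative in $x$ or $z$. The point is that $\|\partial v_j\|\leq C\lambda^{-j}$, which grows more slowly than the constant mode. The sequence $\xi_j=\partial(v_j-\tilde v_j)$ has $\xi_0=\partial G$ and
$\|\xi_j\|\leq C\lambda^{-j}$. It satisfies
\[
 \xi_{j+1}-\tilde\cL_j\xi_j=\big(D\tilde\cR(v_j,\gamma_j)-D\tilde\cR(\tilde v_j,\gamma_j)\big)(\partial v_j,\partial\gamma_j)+\partial\big((1-\varphi_j)e_j\big),
\]
and by \eqref{shadow} the right side is $O(d^\nu\lambda^{-3j/2})$. Let $\xi_j'$ be the sequence of Lemma~\ref{Center}\textsc{(ii)} for $\xi=\xi_0$. Then $\xi_0-\xi_0'$ is the constant $\ell(\partial G)$, and
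$\|\xi_b-\xi_b'\|\leq C\lambda^{-5b/4}$. Lemma~\ref{Dich} with $\theta=\frac32$ gives
\[
 |\ell(\partial G)|\leq C(\lambda^{b/4}+d^\nu)\leq Cd^\nu .
\]
Since $\partial F=\ell(\partial G)+(\partial\ell)(G)$, we conclude that $|\nabla_{x,z}F(X_i)|\leq Cd^\nu$.

By \eqref{ift}, the point $(x_i,Z(x_i),T(x_i))$ lies within Euclidean distance $Cd^\nu$ of $X_i$, so the same bound holds there. Differentiating $F(x,Z(x),T(x))=0$ gives $|\nabla T(x_i)|\leq Cd^\nu$. Moreover,
\[
 d^2\leq C(|x_i|+|z_i|+|t_i|)\leq C|x_i|+Cd^\nu .
\]
Hence for large $i$, $x_i\neq0$ and $|\nabla T(x_i)|\leq C|x_i|^{\nu/2}\leq C|x_i|^N$. Lemma~\ref{Algebra} completes the proof.
\end{proof}

\section{How the potential depends on the metric}\label{Perturb}

Fix $k$, an integer $\Lambda$, and a closed coordinate ball $U\subset Y$. Let $\fB=\fB(k,\Lambda,U)$ be the set of $g\in\fG$ for which there exist $\cM$ and $X_0$ such that [A1]--[A3] hold with the modulus $\ve_*$,
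$B(p_0,1/\Lambda)\subset U$, and $X_0$ admits a flat sequence.

\begin{theorem}\label{Nowhere}
The set $\fB$ is nowhere dense in $\fG$.
\end{theorem}

\subsection{The perturbations}
Suppose that $\fB$ is dense in a neighborhood $\mathcal O$ of some $g_0\in\fG$. Let $\chi_U$ be a cutoff supported in the chart and equal to $1$ near $U$. Choose $M\geq\sigma+9$ so that $\mathcal O$ contains $e^{2\chi_U\phi}g_0$ whenever $\phi$ is smooth and small enough in
$C^{M-1}$. Choose an irrational $D>2M+2$, and put
\[
 D_0=\lfloor D\rfloor+2,\qquad D_1=(M+2)\big\{(n+1)+(n+1)^2+\rank\Pi^{-D}\big\}.
\]
The eigenvalues of $\cL$ are fixed rational powers of $\lambda$. Hence $\rank\Pi^{-D}$ depends only on $n$, $k$, and $D$, and not on $N$ or $\lambda$. So by Lemma~\ref{Algebra} we can choose $N>D_0$ with
\begin{equation}\label{chooseN}
 \codim\Sigma_N>D_1+\dim\cP_{D_0}.
\end{equation}
We use Section~\ref{Potential} with this $N$ and with $\nu=2N+2M+4$.

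Given a finite symmetric set $\cF\subset2\pi\bZ^{n+1}$, let $\cV$ be the Euclidean space of real trigonometric polynomials $\Phi(p)=\sum_{\alpha\in\cF}\hat\Phi_\alpha e^{\mathrm i\alpha\cdot p}$. For $|\Phi|\leq1$, put
\[
 g_\Phi:=\exp\big\{2\rho^M\chi_U(p)\,\Phi(p/\rho)\big\}\,g_0 .
\]
For large $J$ these metrics lie in $\mathcal O$. They satisfy [Cg] with $C_0$ independent of $J$.

We now write down the response of the potential to such a perturbation. For $0\neq\xi\in\bR^k$ and $\zeta\in\bR^{m+1}$, let
\[
 f_\zeta(t):=\frac1{r_0}\avg_\omega\big\{(2m-\mathrm inr\zeta\cdot\omega)e^{\mathrm ir\zeta\cdot\omega}\big\}\Big|_{r=r_0\sqrt{|t|}},\qquad
 \Theta(\xi,\zeta):=\int_{-\infty}^0e^{|\xi|^2t}f_\zeta(t)\,\mathrm dt,
\]
where $\avg_\omega$ is the average over $\bS^m$. Given a frame $E$, write $E^{\mathsf T}\alpha=(\xi_\alpha,\zeta_\alpha)$. For $\vartheta\in\bR^{n+1}/\bZ^{n+1}$, define a linear map $\cJ_{E,\vartheta}:\cV\to\cP_N/\cP_{D_0}$ by
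\[
 \cJ_{E,\vartheta}\Phi:=j^N\Big(\frac2{r_0}\sum_{\xi_\alpha\neq0}\hat\Phi_\alpha e^{\mathrm i\alpha\cdot\vartheta}\,\Theta(\xi_\alpha,\zeta_\alpha)\,e^{\mathrm i\xi_\alpha\cdot x}\Big)\mod\cP_{D_0}.
\]

\begin{lemma}\label{Onto}
Given a compact set of frames, one can choose $\cF$ so that $\cJ_{E,\vartheta}$ is onto for all $E$ in that set and all $\vartheta$.
\end{lemma}

\begin{proof}
The function $\Theta$ is continuous and homogeneous of degree $-2$, and $\Theta(\xi,0)=r_0|\xi|^{-2}$. So $\Theta\neq0$ on a cone $\{|\zeta|<c|\xi|\}$. No nonzero polynomial vanishes at all the points of a lattice that lie in an open cone. Hence for each $E$ there are
finitely many $\alpha$, with $E^{\mathsf T}\alpha$ in that cone, such that no nonzero polynomial of degree at most $N$ vanishes at all the $\xi_\alpha$. By duality, the jets $j^Ne^{\mathrm i\xi_\alpha\cdot x}$ span $\cP_N\otimes\mathbb C$. The same $\alpha$ work for
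nearby frames, so compactness gives a finite $\cF$, which we symmetrize. The complexification of $\cJ_{E,\vartheta}$ is then onto, and so is $\cJ_{E,\vartheta}$.
\end{proof}

We fix $\cF$ for the compact set of frames that are orthonormal for some metric satisfying [A1].

For each large even $J$, let $\cE_J$ be a maximal $\rho$-separated subset of the unit ball of $\cV$. For each $\Phi\in\cE_J$, choose a metric $g\in\fB$ within $\rho^{M+2}$ of $g_\Phi$ in $C^{\sigma+2N+20}(U)$. Choose a corresponding flow and point $X_0=(p_0,t_0)$, with its frame
$E$ and its potential $T=T_\Phi$ at scale $\rho$. By Theorem~\ref{Flat},
\begin{equation}\label{allbad}
 j^NT_\Phi\in\Sigma_N\qquad\text{for all }\Phi\in\cE_J .
\end{equation}

The triples $(p_0,E,\Pi^{-D}v_0(0))$ lie in a bounded set, which can be covered by $C\rho^{-D_1}$ sets of diameter $\rho^{M+2}$. So there is a subset $\cE_J'\subset\cE_J$ on which these triples agree to within $\rho^{M+2}$, with
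\begin{equation}\label{many}
 \#\cE_J'\geq c\rho^{D_1-\dim\cV}.
\end{equation}
Pass to a subsequence of $J$ along which, uniformly on $\cE'_J$, we have $E\to E_*$ and $p_0/\rho\to\vartheta$ modulo $\bZ^{n+1}$. Write $\cJ=\cJ_{E_*,\vartheta}$.

\subsection{Comparing two flows}
The flows just chosen are unrelated to one another. Nevertheless, within $\cE_J'$ their potentials depend almost linearly on $\Phi$, modulo $\cP_{D_0}$.

\begin{lemma}\label{Compare}
Let $\Phi\neq\Phi'$ lie in $\cE_J'$, and put $h=\rho^M|\Phi-\Phi'|$. Then
\[
 \|T_\Phi-T_{\Phi'}\|_{C^{N+1}}\leq Ch .
\]
If $(\Phi-\Phi')/|\Phi-\Phi'|\to\Psi$ along a sequence $J\to\infty$, then $h^{-1}j^N(T_\Phi-T_{\Phi'})\to\cJ\Psi$ in $\cP_N/\cP_{D_0}$.
\end{lemma}

\begin{proof}
Primes refer to the objects attached to $\Phi'$. Note that $h\geq\rho^{M+1}$.

\textsc{Step 1: the flows.} We have $|\partial^l(g-g')|\leq Ch\rho^{-l}$ for $l\leq\sigma+2N+20$, and the centers and frames differ by at most $\rho^{M+2}$. So by [A1],
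\[
 \|\gamma_j(0)-\gamma_j'(0)\|\leq Ch\lambda^{(\sigma+7)j}\qquad\text{for }-J/2\leq j\leq0 .
\]
For these $j$, estimate \eqref{e0} gives $\|e_j(0)\|+\|e'_j(0)\|\leq2\rho^{\nu/2}\leq h$. Thus $w_j=v_j(0)-v_j'(0)$ satisfies
\[
 w_{j+1}=\cL_jw_j+O\big(h\lambda^{(\sigma+7)j}\big),
\]
where $\cL_j$ is an average of $D_v\cR$. Here we use only the case $l=3$ of Lemma~\ref{Renorm}\textsc{(ii)}, which also shows that $\sup_j\|\cL_j-\cL\|\to0$. Apply Lemma~\ref{Dich} with $\theta=-D$, $a=-J/2$, and $b=0$. Since $D>\sigma+7$, it gives
\[
 \lambda^{-Dj}\|w_j\|\leq C\big(\rho^{D/2}+\rho^{M+2}+h\big)\leq Ch .
\]

Let $r$ and $r'$ be the radius functions of the two flows, magnified by $\rho^{-1}$. Put $s=\lambda^j$, with $-J/2\leq j\leq-1$. By \eqref{Lip} and Lemma~\ref{Step}\textsc{(i)},
\begin{equation}\label{growth}
 |r-r'|\leq Chs^{D+1}e^{4\lambda|x|^2/s^2}\qquad\text{for }t\in s^2I_\lambda,\ |x|<sR_j/4 .
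\end{equation}

\textsc{Step 2: the potentials.} The function $r-r'$ solves a linear parabolic equation whose inhomogeneous term comes from the difference of the metrics. By [Cg] and Schauder estimates, \eqref{growth} with $j=-1$ gives bounds $Che^{8\lambda^3|x|^2}$ for its derivatives of
parabolic order up to $\sigma+2N+4$, for $t$ near $-1$ and $|x|\leq2R_0$. Hence $v_0(X)-v_0'(X)$ is $O(h)$ in $C^{N+1}(P(0,c_0);\cH)$.

The other components of $\sd(X)-\sd'(X)$ are also $O(h)$ in $C^{N+1}$, by the bound for $g-g'$, by [Cg], and by \eqref{eN}. Since $F$, $G$, $\sd$, and $\sd'$ are bounded in $C^{N+3}$, the implicit function theorem gives
\[
 \|T-T'\|_{C^{N+1}}+\|Z-Z'\|_{C^{N+1}}\leq Ch .
\]

\textsc{Step 3: the limit.} It suffices to treat a subsequence along which $(T-T')/h\to\dot T$ in $C^N$ and $(r-r')/h\to\dot r$ locally on $\{t<-\frac14\}$. Both $r$ and $r'$ tend to $r_0\sqrt{|t|}$. The difference of the magnified metrics, divided by $h$, tends locally to
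$2\phi I$, where $\phi(w)=\Psi(\vartheta+E_*w)$.

In the metric $e^{2\phi}I$, a hypersurface moving by \mcf\ has Euclidean outward speed $-e^{-2\phi}(H+n\partial_{\mathbf n}\phi)$, where $H$ and $\mathbf n$ are its Euclidean mean curvature and outward normal. Therefore
\[
 \partial_t\dot r=\Delta_x\dot r+\frac{\Delta_{\bS^m}\dot r+m\dot r}{2m|t|}+\Big(\frac{2m}r\phi-n\partial_r\phi\Big)\Big|_{r=r_0\sqrt{|t|}} .
\]
Extend $\dot r$ to all $t<0$ by solving this equation, which \eqref{growth} permits. Then $W:=\sqrt{|t|}\avg_\omega\dot r$ satisfies
\begin{equation}\label{heat}
 \partial_tW=\Delta_xW+\sum_{\alpha\in\cF}\hat\Psi_\alpha e^{\mathrm i\alpha\cdot\vartheta}f_{\zeta_\alpha}(t)\,e^{\mathrm i\xi_\alpha\cdot x},
\end{equation}
and is continuous up to $t=0$.

Subtract the equations $F(\sd(x,Z,T))=0$ and $F(\sd'(x,Z',T'))=0$, and divide by $h$. At these points the data tend to $0$, so $\partial_tF\to-r_0/2$ and $\nabla_zF\to0$. By \eqref{dG},
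\[
 \frac{r_0}2\dot T(x)=\Pi_0\dot v_0+\sum_{j\geq0}\lambda^{2j+2}\Pi_0D_\gamma\cR(0,0)\dot\gamma_j=\lim_{j\to\infty}\lambda^{2j}\Pi_0\dot v_j ,
\]
where
\[
 \dot\gamma_j(w)=2\phi\big((x,0)+\lambda^jw\big)I,\qquad\dot v_j(y,\omega)=\lambda^{-j}\dot r(x+\lambda^jy,\omega,-\lambda^{2j}).
\]
Here the terms $\varphi_je_j/h$ vanish in the limit by \eqref{eN}. The quotients $(\gamma_j-\gamma_j')/h$ are bounded and converge locally. This suffices, because $D_\gamma\cR(0,0)$ is given by integration against a heat kernel. The second equality holds because
$\dot v_{j+1}=\cL\dot v_j+D_\gamma\cR(0,0)\dot\gamma_j$. As $\Pi_0$ is the Gaussian mean, we obtain
\[
 \dot T(x)=\frac2{r_0}W(x,0).
\]

It remains to compute $W(\cdot,0)$. A source $f_\zeta(t)e^{\mathrm i\xi\cdot x}$ in \eqref{heat} has the particular solution
\[
 e^{\mathrm i\xi\cdot x}\int_{-\infty}^te^{-|\xi|^2(t-t')}f_\zeta(t')\,\mathrm dt'\quad\text{if }\xi\neq0,\qquad\int_0^tf_\zeta(t')\,\mathrm dt'\quad\text{if }\xi=0 .
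\]
Both are $O((1+|t|)^{3/2})$. Subtracting these solutions from $W$ leaves an ancient solution $W_0$ of the heat equation. By \eqref{growth},
\[
 |W_0(x,-s^2/2)|\leq Cs^{D+2}e^{4\lambda|x|^2/s^2}\qquad\text{for }s=\lambda^{-1},\lambda^{-2},\dots
\]
The heat kernel representation from time $-s^2/2$ gives $|\nabla^lW_0(x,0)|\leq Cs^{D+2-l}$ for $|x|\leq s$. Letting $s\to\infty$ shows that $W_0(\cdot,0)\in\cP_{D_0}$. Hence $j^N\dot T=\cJ\Psi$ modulo $\cP_{D_0}$.
\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Theorem~\ref{Nowhere}]
Let $\pi$ be the orthogonal projection of $\cV$ onto $\ker\cJ$. By \eqref{allbad}, and because $\Sigma_N$ is a cone, the map
\[
 \iota(\Phi):=\big(\rho^{-M}j^NT_\Phi,\ \pi\Phi\big)
\]
sends $\cE_J'$ into the algebraic set $\Sigma_N\times\ker\cJ$. By Lemma~\ref{Compare}, its image has bounded diameter.

There is $c>0$ such that $|\iota(\Phi)-\iota(\Phi')|\geq c|\Phi-\Phi'|$ on $\cE_J'$ for all large $J$. For otherwise Lemma~\ref{Compare} would produce a unit vector $\Psi$ with $\cJ\Psi=0$ and $\pi\Psi=0$. So $\iota$ is injective, and its image is $c\rho$-separated.

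The intersection of a real algebraic set of dimension $e$ with any unit ball can be covered by $C\rho^{-e}$ balls of radius $\rho$, with $C$ independent of the ball \cite[Chapter~5]{YC}. Hence
\[
 \#\cE_J'\leq C\rho^{-\dim\Sigma_N-\dim\ker\cJ}.
\]
By Lemma~\ref{Onto}, $\dim\ker\cJ=\dim\cV-\dim\cP_N+\dim\cP_{D_0}$. Comparing with \eqref{many} as $\rho\to0$ gives
\[
 \codim\Sigma_N\leq D_1+\dim\cP_{D_0},
\]
which contradicts \eqref{chooseN}.
\end{proof}

\section{Proof of the Main Theorem}\label{Finish}

\begin{proof}[Proof of the Main Theorem]
Cover $Y$ by the interiors of countably many closed coordinate balls $U$. By Theorem~\ref{Nowhere}, the metrics that lie in none of the countably many sets $\fB(k,\Lambda,U)$ form a residual subset of $\fG$. Let $g$ be such a metric, and let $X_0$ be a
$k$-cylindrical singularity of any flow in $(Y,g)$.

Suppose first that $k=0$. Then every tangent flow at $X_0$ is the shrinking sphere, whose only singular point is the origin. Hence $\fr(X)\geq c\,d(X,X_0)$ near $X_0$. This gives Part~\textsc{(i)}. It also shows that $d(X_i,X_0)\leq C\ell_i$ in
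Part~\textsc{(ii)}, so that the limit there is a translate of the tangent flow.

Now let $k\geq1$. By Section~\ref{Assume} and Corollary~\ref{Modulus}, Assumptions [A1]--[A3] hold with the modulus $\ve_*$ for some $\Lambda$, with $B(p_0,1/\Lambda)$ contained in some $U$. Since $g\notin\fB(k,\Lambda,U)$, there is no flat sequence. This proves Part~\textsc{(i)}.

For Part~\textsc{(ii)}, let $d_i=d(X_i,X_0)$. If $\ell_i\geq d_i^{3/4}$ along a subsequence, the limit is the tangent cylinder. Otherwise, Part~\textsc{(i)} gives $d_i^\kappa\leq\ell_i\leq d_i^{3/4}$. Take the chain at $X_i$ from
Lemma~\ref{Riccati}\textsc{(ii)}, and define $j_2$ by $s_{j_2+1}<\ell_i\leq s_{j_2}$. Then $j_2-j_1\to\infty$ and $j_2\leq3\kappa j_1$. After passing to a subsequence, one of two cases occurs.

If the chain is balanced up to $j_2$, then $\delta_{j_2-l}\to0$ for each $l\geq0$. So the limit is a round cylinder at a sequence of times tending to $-\infty$, and hence is the shrinking cylinder.

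If not, apply Lemma~\ref{Escape} to the first unbalanced link. Since $\ell_i\geq\fr(X_i)\geq cs_{j'}$, the difference $j'-j_2$ is bounded below. If it stays bounded, that lemma identifies the limit. If it tends to infinity, then \eqref{escaperate} again gives
$\delta_{j_2-l}\to0$, and the limit is the shrinking cylinder.

For Part~\textsc{(iii)}, a mean convex flow is smooth for a short time, so its singular set in $Y\times[0,t_1]$ is compact. By Theorem~A and Part~\textsc{(i)}, that set is discrete, and hence finite. If $n\leq6$ and the flow does not become extinct, then it converges smoothly to a
minimal hypersurface as $t\to\infty$ \cite[Section~11]{Wh00}. So it has no singular points at large times.
\end{proof}

\appendix

\section{Proofs of Lemmas~\ref{Renorm} and \ref{Step}}\label{AppA}

\begin{proof}[Proof of Lemma~\ref{Renorm}]
We first turn an arbitrary $v\in H^\sigma_{\mathrm{loc}}$ into a slowly varying tube. Let $\epsilon_1>0$ be small. Let $\varkappa:\bR\to[-2\epsilon_1,K_*+1]$ be smooth, with bounded derivatives, and equal to the identity on $[-\epsilon_1,K_*]$. Let $\bar v(y)$ be the
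convolution of $\varkappa(\avg_\omega v)$ with a fixed nonnegative mollifier, so wide that $\|\nabla\bar v\|_{C^2}\leq\epsilon_1$ for every $v$. Let $\{\beta_i\}_{i\in\bZ^k}$ be a partition of unity by translates of a bump function. Put
\[
 \cT v:=\bar v+\sum_i\chi\big(\epsilon_1^{-2}\|\beta_i(v-\bar v)\|_{H^\sigma}^2\big)\,\beta_i(v-\bar v).
\]
By Sobolev embedding, $\|\cT v-\bar v\|_{C^3}\leq C\epsilon_1$. If $\epsilon$ is small enough, then $\cT v=v$ for all admissible $v$. The map $\cT$ is smooth and local: the $C^3$ norm of $D^l\cT(v)[h_1,\dots,h_l]$ over $B_1(y)$ is bounded by a constant times the
product of the $H^\sigma$ norms of the $h_i$ over a ball of fixed radius about $y$.

For tubes, \mcf\ is a quasilinear parabolic equation for $r(x,\omega,t)$, whose coefficients involve $\gamma$ and $\partial\gamma$ at $(x,r\omega)$. On $[-1,-\frac14\lambda^2]$, the function
\[
 \sqrt{(r_0+\bar v)^2-2m(t+1)}
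\]
is at least $\lambda/2$, and it solves this equation with initial value $r_0+\cT v$ up to errors $O(\epsilon_1)$. The linearization there is uniformly parabolic. So for small $\epsilon_1$, the implicit function theorem in parabolic $C^{2,1/2}$ spaces gives a
solution $r$ that is $O(\epsilon_1)$-close to this function. It is $l+1$ times differentiable with respect to $\cT v$ and $\gamma\in\Gamma^l$. We use this solution to define $\cR$.

The derivatives of $r$ with respect to $(v,\gamma)$ solve linear parabolic equations with bounded H\"older coefficients. The diffusion in the $x$ directions is at most $2$, and the sources are sums of products of lower derivatives. If the initial value and source of such an
equation are at most $e^{a|x-x_0|^2}$ with $0<a\leq\frac1{40}$, then
\[
 \exp\big\{C(t+1)+a(t+2)|x-x_0|^2\big\}
\]
is a barrier. So the solution is at most $Ce^{2a|x-x_0|^2}$, and Schauder estimates bound its local $C^{2,1/2}$ norms by $Ce^{3a|x-x_0|^2}$.

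Now let $h_1,\dots,h_i$ be compactly supported directions. Each satisfies
\[
 \|h\|_{H^\sigma(B_1(x)\times\bS^m)}\leq Ce^{2\lambda|x|^2}\|h\|\leq C\big(e^{4\lambda|x_0|^2}\|h\|\big)e^{4\lambda|x-x_0|^2}.
\]
We apply the preceding estimate inductively for $i\leq l+1\leq N+6$. The exponents $a$ that occur are at most $C(N)\lambda$, which is less than $\frac1{40}$ for small $\lambda$. Evaluating near $x_0$ and using interior estimates, we obtain, for $t\in I_\lambda$,
\[
 \|D_v^ir[h_1,\dots,h_i]\|_{C^{\sigma+2}(B_1(x_0)\times\bS^m)}\leq Ce^{4i\lambda|x_0|^2}\|h_1\|\cdots\|h_i\| .
\]
Derivatives in $\gamma$ are treated in the same way and contribute no weight.

The case $i=1$ gives \eqref{Lip}. With $x_0=\lambda y$, the weight becomes $e^{4i\lambda^3|y|^2}$, which is square integrable against $e^{-2\lambda|y|^2}$. So the derivatives of $\cR$ of order at most $l+1$ are bounded on the dense subspace of compactly supported $v$.
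Hence $\cR$ has a $C^l$ extension from that subspace. This extension is the map defined above, because local convergence of $\cT v$ implies local convergence of $r$. Finally, $\cL$ improves both the regularity and the weight, so it is compact.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Step}]
We have $\|\nabla v\|_{C^{\sigma-1}}\leq C(\epsilon_0+K_*/R)$, so $v$ is admissible.

We claim that in $Q_{R/2}\times[-1,-\frac14\lambda^2]$, the flow is a tube with small gradient and with radius in $[\lambda/2,r_0+K_*+1]$. By pseudolocality \cite[Theorem~1.5]{INS}, which for unit-regular flows in these metrics follows from the local regularity theorem
\cite{Wh05}, this holds for a definite initial time. Suppose it failed later along a sequence with $\epsilon_0\to0$ and $R\to\infty$. Translate the point of failure to bounded distance. We obtain a limit flow in Euclidean space that starts either from the empty set or,
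smoothly, from a round cylinder of radius in $[r_0,r_0+K_*]$. This limit is empty or is the shrinking cylinder, so it has no singular points before time $0$. Hence the convergence is smooth, a contradiction.

On $\{|x|<R/2\}$, the difference $r-r_{v,\gamma}$ is bounded and vanishes at $t=-1$. It solves a linear parabolic equation with bounded coefficients, whose diffusion in the $x$ directions is at most $2$. So a Gaussian barrier and interior estimates give the bound
$Ce^{-R^2/200}$ on $\{|x|\leq R/4\}$. The cutoff $\chi_{R^+}$ acts only where $|y|\geq R/4$, and $\cR(v,\gamma)$ is bounded in $C^\sigma$. So the cutoff costs at most $Ce^{-\lambda R^2/17}$ in $\cH$. This proves Part~\textsc{(i)}.

For Part~\textsc{(ii)}, apply \eqref{Lip} with $(v',\gamma')=(c,0)$ and $|x|\leq4\lambda R$. Together with Part~\textsc{(i)}, it gives the bound
\[
 Ce^{(64\lambda^3-\lambda^2)R^2}+Ce^{-R^2/200}\leq e^{-\lambda^2R^2/2}.\qedhere
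\]
\end{proof}

\section{Proof of Lemma~\ref{Center}}\label{AppB}

\begin{proof}[Proof of Lemma~\ref{Center}]
We use a scale of exponential weights, as in \cite{VG}. Let $\theta_0=1/(4N+20)$. Only finitely many values of $\theta$ occur below, so for small $\delta_1$, Lemma~\ref{Dich} applies to all of them.

First fix a finite $b$, and impose the extra condition $\Pi_u\tilde v_b=0$. By Lemma~\ref{Dich} with $\theta=\theta_0$ and the contraction principle, there is a unique solution $\tilde v^b_j$, $0\leq j\leq b$. It is $O(\lambda^{-\theta_0j})$, and it depends on $\sd$ in a $C^{N+5}$ way.
Its derivative of order $i\geq1$ solves the linearized recurrence, with a source built from products of lower derivatives of total order at most $i$. By induction and Lemma~\ref{Dich} with $\theta=i\theta_0$, that derivative is $O(\lambda^{-i\theta_0j})$, uniformly in $b$.

Next, solve $\xi'_{j+1}=D_v\tilde\cR(\tilde v_j^b,\gamma_j)\xi_j'$ with $(1-\Pi_0)(\xi_0'-\xi)=0$ and $\Pi_0\xi_b'=0$. Put $\ell^b(\xi)=\xi-\xi_0'$, which is a constant. The same induction with $\theta=\frac54+i\theta_0$ bounds the derivative of $\xi_j'$ of order
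$0\leq i\leq N+4$ by $C\lambda^{-(5/4+i\theta_0)j}\|\xi\|$.

For $b'>b$, Lemma~\ref{Dich} with $\theta=\frac12$ gives $\|\tilde v_j^b-\tilde v_j^{b'}\|\leq C\lambda^{b/4-j/2}$. With $\theta=\frac74$ it then gives $\|\ell^b-\ell^{b'}\|\leq C\lambda^{b/4}$. So $\tilde v_j^b$ and $\ell^b$ converge uniformly as
$b\to\infty$. By interpolation they converge locally in $C^{N+3}$, and the limits have the stated bounds.

Uniqueness follows by applying Lemma~\ref{Dich} to the difference of two solutions and letting $b\to\infty$, with $\theta=\frac34$ in Part~\textsc{(i)} and $\theta=\frac74$ in Part~\textsc{(ii)}.
\end{proof}

\section{Proof of Lemma~\ref{Algebra}}\label{AppC}

\begin{proof}[Proof of Lemma~\ref{Algebra}]
Let $c_l(P)=\dim\bR[x]/((\nabla P)+\fm^l)$. It depends only on $j^lP$. The condition $c_N\geq N$ bounds the rank of a matrix that is linear in $P$, so $\Sigma_N$ is an algebraic cone.

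The sequence $c_l$ starts at $c_0=0$ and is nondecreasing. If $c_l=c_{l+1}$, then $\fm^l\subset(\nabla P)+\fm^{l+1}$, and the sequence is constant from then on. So if $P\notin\Sigma_N$, it is constant for $l\geq N-1$, and
\[
 \fm^{N-1}\subset(\nabla P)+\fm^N .
\]
For $P=j^NT$ this gives $|x|^{N-1}\leq C|\nabla T(x)|+C|x|^N$ near $0$, which proves the last assertion.

It also shows that truncation maps $\Sigma_{N'}$ into $\Sigma_N$ for $N'>N$, so the codimension is nondecreasing. Now let $N'=N^k+1$. For $P\in\cP_N$, put $P'=P+\sum_ix_i^{N+1}$. Modulo $(\nabla P')$, each $x_i^N$ equals a polynomial of lower degree. So
$\bR[x]/(\nabla P')$ is spanned by $N^k$ monomials, and $P'\notin\Sigma_{N'}$. Thus each fiber of $\Sigma_{N'}\to\Sigma_N$ is a proper algebraic subset of the corresponding fiber of $\cP_{N'}\to\cP_N$. Hence $\codim\Sigma_{N'}>\codim\Sigma_N$.
\end{proof}

\begin{thebibliography}{99}

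\bibitem{AV} S.~Angenent and J.~Vel\'azquez, \emph{Degenerate neckpinches in mean curvature flow}, J. Reine Angew. Math. \textbf{482} (1997).

\bibitem{BL1} R.~Bamler and Y.~Lai, \emph{The PDE-ODI principle and cylindrical mean curvature flows}, arXiv:2512.25050.

\bibitem{BL2} R.~Bamler and Y.~Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem{BSW} R.~Bamler, F.~Schulze, and L.~Wang, \emph{Morse resolution of mean curvature flows with cylindrical singularities}, arXiv:2609.18687.

\bibitem{BK} J.~Bricmont and A.~Kupiainen, \emph{Universality in blow-up for nonlinear heat equations}, Nonlinearity \textbf{7} (1994).

\bibitem{CIM} T.~Colding, T.~Ilmanen, and W.~Minicozzi, \emph{Rigidity of generic singularities of mean curvature flow}, Publ. Math. IH\'ES \textbf{121} (2015).

\bibitem{CM12} T.~Colding and W.~Minicozzi, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. \textbf{175} (2012).

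\bibitem{CM15} T.~Colding and W.~Minicozzi, \emph{Uniqueness of blowups and {\L}ojasiewicz inequalities}, Ann. of Math. \textbf{182} (2015).

\bibitem{CM16} T.~Colding and W.~Minicozzi, \emph{The singular set of mean curvature flow with generic singularities}, Invent. Math. \textbf{204} (2016).

\bibitem{CMP} T.~Colding, W.~Minicozzi, and E.~Pedersen, \emph{Mean curvature flow}, Bull. Amer. Math. Soc. \textbf{52} (2015).

\bibitem{DHS} J.~Daniels-Holgate, O.~Hershkovits, and G.~Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.

\bibitem{FL} S.~Filippas and W.~Liu, \emph{On the blowup of multidimensional semilinear heat equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{10} (1993).

\bibitem{Fin} \emph{Finiteness of connected components of the singular set for mean curvature flow with cylindrical singularities}, preprint, arXiv:2612.10428.

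\bibitem{Ga} Z.~Gang, \emph{On the dynamics of formation of generic singularities of mean curvature flow}, arXiv:1708.03484.

\bibitem{GK} Z.~Gang and D.~Knopf, \emph{Universality in mean curvature flow neckpinches}, Duke Math. J. \textbf{164} (2015).

\bibitem{Ha} R.~Haslhofer, \emph{Mean curvature flow through singularities}, arXiv:2510.01355.

\bibitem{HH} R.~Haslhofer and O.~Hershkovits, \emph{Singularities of mean convex level set flow in general ambient manifolds}, Adv. Math. \textbf{329} (2018).

\bibitem{HV} M.~Herrero and J.~Vel\'azquez, \emph{Blow-up behaviour of one-dimensional semilinear parabolic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{10} (1993).

\bibitem{HZ} S.~Hirsch and J.~Zhu, \emph{Uniqueness of blowups for forced mean curvature flow}, arXiv:2310.08005.

\bibitem{Hu} G.~Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. \textbf{31} (1990).

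\bibitem{Il} T.~Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. \textbf{108} (1994).

\bibitem{INS} T.~Ilmanen, A.~Neves, and F.~Schulze, \emph{On short time existence for the planar network flow}, J. Differential Geom. \textbf{111} (2019).

\bibitem{SWX} A.~Sun, Z.~Wang, and J.~Xue, \emph{Regularity of cylindrical singular sets of mean curvature flow}, arXiv:2509.01707.

\bibitem{SX} A.~Sun and J.~Xue, \emph{Generic mean curvature flows with cylindrical singularities I: the normal forms and nondegeneracy}, arXiv:2210.00419.

\bibitem{Sz1} G.~Sz\'ekelyhidi, \emph{Nondegenerate neck pinches along the mean curvature flow}, arXiv:2603.11022.

\bibitem{Sz2} G.~Sz\'ekelyhidi, \emph{Mean convex flows with surgery}, arXiv:2606.00964.

\bibitem{To} J.-C.~Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\bibitem{Ts} R.~Tsiamis, \emph{Mean curvature flows with prescribed singular sets}, arXiv:2604.14139.

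\bibitem{VG} A.~Vanderbauwhede and S.~van Gils, \emph{Center manifolds and contractions on a scale of Banach spaces}, J. Funct. Anal. \textbf{72} (1987).

\bibitem{Wh91} B.~White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. \textbf{40} (1991).

\bibitem{Wh00} B.~White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem{Wh02} B.~White, \emph{Evolution of curves and surfaces by mean curvature}, Proceedings of the ICM, Beijing, 2002.

\bibitem{Wh03} B.~White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{Wh05} B.~White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. \textbf{161} (2005).

\bibitem{YC} Y.~Yomdin and G.~Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

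\bibitem{Zh} J.~Zhang, \emph{On the stability of cylindrical singularities of the mean curvature flow}, arXiv:2111.10111.

\end{thebibliography}

\end{document}
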